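\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title[Critical exponents of the hierarchical Edwards--Anderson model]{Critical exponents of the hierarchical Edwards--Anderson model below the upper critical dimension}
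\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B44; secondary 82B27, 82B28, 60K35.}

\begin{document}

\begin{abstract}
We consider the Ising spin glass on Dyson's hierarchical lattice with branching number $L$, in which two spins at distance $r$ have a centered Gaussian coupling with variance of order $r^{-1-\alpha}$. For $1/3<\alpha<1$, its critical behavior is predicted to differ from that of the Sherrington--Kirkpatrick (SK) model. We prove this for every such $\alpha$ and every sufficiently large fixed $L$. At the critical temperature, the spin glass correlation function is of order $r^{\alpha-1}$, the overlap of $N$ spins has scale $N^{-(1-\alpha)/2}$ and is non-Gaussian, and the response to a random field has exponent $\delta=(1+\alpha)/(1-\alpha)$. The mean-field value is $\delta=2$.

The proof is a renormalization argument in which each step is an SK model with random vector spins, just beyond its critical window. We determine the overlap distribution of this model, uniformly in the dimension and length of the spins, by combining a cavity identity with stochastic localization.
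\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{s:intro}

Fix an integer $L\ge2$ and an exponent $\alpha\in(0,1)$. For $n\ge0$, put $N=L^n$ and $\Lambda_n=\{0,\ldots,N-1\}$. For $0\le k\le n$, let $\cB_k$ be the partition of $\Lambda_n$ into consecutive intervals of length $L^k$, called $k$-blocks. The distance $\dist(i,j)$ between distinct sites is the size of the smallest block containing both. The hierarchical Edwards--Anderson model \cite{FJP} has Hamiltonian
\[
H_n(\sigma)=\sum_{k=1}^n L^{-\alpha(k-1)/2}\sum_{B\in\cB_k}\frac1{\sqrt{2|B|}}\sum_{i,j\in B}g^B_{ij}\sigma_i\sigma_j,
\qquad \sigma\in\{\pm1\}^{\Lambda_n},
\]
where the $g^B_{ij}$ are independent standard Gaussians. Thus every block carries its own Sherrington--Kirkpatrick (SK) interaction, and the total coupling between $i$ and $j$ has variance of order $\dist(i,j)^{-1-\alpha}$. In terms of the block overlaps $R_B=|B|^{-1}\sum_{i\in B}\sigma^1_i\sigma^2_i$,
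\begin{equation}\label{e:cov}
\E H_n(\sigma^1)H_n(\sigma^2)=\frac12\sum_{k=1}^nL^{-\alpha(k-1)}L^k\sum_{B\in\cB_k}R_B^2 .
\end{equation}
We write $\la\cdot\ra_{n,\beta}$ for the average over independent samples from the Gibbs measure proportional to $e^{\beta H_n}$, and $R_{1,2}=R_{\Lambda_n}$. The spin glass susceptibility and the critical inverse temperature are
\[
\chi(\beta)=\sup_n N\,\E\la R_{1,2}^2\ra_{n,\beta}=\sup_n\sum_{j\in\Lambda_n}\E\la\sigma_0\sigma_j\ra_{n,\beta}^2,
\qquad
\beta_c=\inf\{\beta\ge0:\chi(\beta)=\infty\}.
\]

For the SK model, Du and Huang \cite{DH1,DH2} recently showed that the critical overlap has scale $N^{-1/3}$ and identified its limit law. A basic question about spin glasses is how critical behavior changes when the interaction decays with distance. The prediction, due to Kotliar, Anderson and Stein \cite{KAS} for the power-law chain (see \cite{FJP,CP} for the hierarchical model), is that mean-field theory gives the correct exponents for $\alpha<1/3$. For $1/3<\alpha<1$, the critical point should instead be non-Gaussian, with different exponents.

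Our main results establish this non-mean-field behavior when the branching number is a large constant. Let $\mathbb W_2$ denote the $2$-Wasserstein distance and $\delta_x$ the point mass at $x$.

\begin{thm}\label{t:main}
For every $\alpha\in(1/3,1)$ and $\eps>0$ there is $L_0$ such that the following holds for all $L\ge L_0$. We have $1<\beta_c<1+\eps$, and for every $n\ge1$:
\begin{enumerate}
\item For all distinct $i,j\in\Lambda_n$,
\[
(1-\eps)\dist(i,j)^{\alpha-1}\le\E\la\sigma_i\sigma_j\ra_{n,\beta_c}^2\le(1+\eps)\dist(i,j)^{\alpha-1}.
\]
\item The quenched law $P_n$ of $N^{(1-\alpha)/2}R_{1,2}$ under $\la\cdot\ra_{n,\beta_c}$ satisfies
\[
\E\,\mathbb W_2^2\Big(P_n,\tfrac12(\delta_{-1}+\delta_1)\Big)\le\eps .
\]
\end{enumerate}
\end{thm}

We stress that $L$ stays fixed as $n\to\infty$. The second theorem concerns thermodynamic exponents. Add to $\beta_cH_n$ the field $\sqrt h\sum_ig_i\sigma_i$, with independent standard Gaussians $g_i$, and let $Nf_n(h)$ be the expected log partition function. By Gaussian integration by parts,
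\[
\bar q_n(h)=1-\frac{2}{h}\big(f_n(h)-f_n(0)\big)
\]
is the mean overlap, averaged over field variances in $[0,h]$.

\begin{thm}\label{t:exponents}
Let $\alpha\in(1/3,1)$ and let $L$ be sufficiently large. There is $C=C(\alpha,L)$ such that:
\begin{enumerate}
\item For every $h\in(0,1]$ and all sufficiently large $n$,
\[
C^{-1}h^{1/\delta}\le\bar q_n(h)\le Ch^{1/\delta},\qquad\delta=\frac{1+\alpha}{1-\alpha}.
\]
\item For every $\beta<\beta_c$, we have $\chi(\beta)\ge C^{-1}(\beta_c-\beta)^{-2\alpha}$.
\end{enumerate}
\end{thm}

In the SK model $\delta=2$, and $(1+\alpha)/(1-\alpha)>2$ exactly when $\alpha>1/3$. For $\alpha>1/2$, part (b) also rules out the mean-field divergence $(\beta_c-\beta)^{-1}$ of the susceptibility. The choice $\alpha=2/d$ is the usual hierarchical substitute for a short-range model in dimension $d$, so that $\alpha=1/3$ corresponds to the predicted upper critical dimension $6$ \cite{HLC}. Our theorems cover $d=3,4,5$ and give $\delta=(d+2)/(d-2)$.

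We now state the mean-field estimate behind these theorems. It concerns an SK model in which each spin is a vector drawn from its own random measure.

\begin{dfn}\label{d:cell}
A \emph{cell} is a random probability measure $\mu$ on a deterministic finite subset of a Euclidean space, almost surely invariant under $x\mapsto-x$. For independent samples $x^1,x^2,\ldots$ from $\mu$, put $r_{a,b}=(x^a,x^b)$. The cell is \emph{admissible} if
\[
\E\la r_{1,2}^2\ra=1,\qquad \E\la r_{1,2}^{2j}\ra\le j!\ \text{ for all }j\ge2,\qquad w:=\E\la r_{1,2}r_{2,3}r_{3,1}\ra\in[0.9,1.1].
\]
\end{dfn}

For a centered Gaussian variable $Y$, write $\overline Y=Y-\frac12\E Y^2$. Let $\mu_1,\ldots,\mu_L$ be independent copies of a cell, and let $\la\cdot\ra_0$ be the average over samples $\sigma=(x_1,\ldots,x_L)$ from their product. Set $S_{a,b}=(\sigma^a,\sigma^b)/L$. Given $t\ge0$, let $H$ be an independent centered Gaussian process with covariance $\frac{tL}2S_{1,2}^2$, and define
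\begin{equation}\label{e:cell-model}
Z=\la e^{\overline H}\ra_0,\qquad \la f\ra=Z^{-1}\la fe^{\overline H}\ra_0,\qquad \Gamma=L^{-1}\la\sigma\sigma^\top\ra .
\end{equation}
Throughout the paper,
\[
\rho=L^{-(1-\alpha)/2},\qquad\kappa=\frac{3\alpha-1}6>0,\qquad\text{so that}\qquad L\rho^3=L^{3\kappa}.
\]

\begin{thm}[Proved in \S\ref{s:free-energy} and \S\ref{s:overlap}]\label{t:step}
Fix $\alpha\in(1/3,1)$. The following hold as $L\to\infty$, uniformly over admissible cells and $t\in[0,1+3\rho]$, with $q=(t-1)_+/(2w)$.
\begin{enumerate}
\item $\E\log Z\ge-L\big(wq^3/6+o(\rho^3)\big)$.
\item For each fixed $\eps>0$, all large $L$ and all $s\ge q+\eps\rho$,
\[
\E\la\one\{|S_{1,2}|\ge s\}\ra\le\exp(-L^\kappa s^2/\rho^2).
\]
\item If $t\ge1+\rho/3$, then $\E\|\Gamma\|_\op^2\ge q^2-o(\rho^2)$.
\end{enumerate}
\end{thm}

The uniform measure on $\{\pm1\}$ is an admissible cell. This case gives the overlap law of the SK model at polynomial distances beyond its critical window.

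\begin{cor}[Proved in \S\ref{ss:flow}]\label{c:SK}
Fix $a\in(0,1/3)$. In the SK model with $N$ spins at $\beta=1+N^{-a}$, we have $N^a|R_{1,2}|\to1$ in probability under $\E\la\cdot\ra$.
\end{cor}

\subsection{Related work}

Dyson \cite{Dyson} introduced the hierarchical ferromagnet, and Bleher and Sinai \cite{BS} constructed non-Gaussian critical points for it. For hierarchical percolation, Hutchcroft \cite{Hut} found the same threshold $1/3$ and the same formula for $\delta$ as above. The correlation inequalities available in those models have no known counterpart for spin glasses with centered couplings.

The hierarchical spin glass was introduced, with $L=2$, by Franz, J\"org and Parisi \cite{FJP}, and its exponents were studied non-rigorously in \cite{CP}. Castellana, Barra and Guerra \cite{CBG} proved existence of the free energy and bounds on it. The recent preprints \cite{LR1,LR2} treat the existence of a transition and replica symmetry breaking in this model and in the power-law chain. We are not aware of an earlier determination of a critical exponent for either model. Spin glasses on diamond lattices, where the renormalization map acts on a single real coupling, are a different family; Collet and Eckmann \cite{CE} studied them, also for large branching number.

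For the SK model, Talagrand \cite[Chapter 11]{Tal} analyzed the approach to criticality from high temperature. Du and Huang \cite{DH1,DH2} treated the critical point by comparison with the spherical model. Cheng, Liu, Shao and Xu \cite{CLSX} extended the comparison of partition functions to supercritical temperatures with $\beta-1=o(N^{-1/4})$. Our starting point is the observation in \cite[\S1.4]{DH2} that the limit law proposed there for $\beta=1+bN^{-1/3}$ becomes bimodal as $b\to+\infty$. We do not use the spherical comparison, since our spins are samples from random measures of unbounded dimension.

Several tools below are standard. They are Guerra's interpolation \cite{Guerra}; the cavity method, Lata\l a's argument and the bound for coupled replicas, all as in \cite{Tal}; and Eldan's stochastic localization \cite{Eldan}, in the Bayesian form of El Alaoui and Montanari \cite{EM}. Theorem~\ref{t:exponents}(b) is in the spirit of the finite-size bound of \cite{CCFS}. Its proof uses the known log-concavity of the disorder as seen from a Gibbs sample; see \cite[\S4]{EAlocal} and the references there.

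\subsection{Proof ideas: renormalization}

Let $V_k=\E\la R_{1,2}^2\ra_{k,\beta}$. After rescaling, the Gibbs measure of a $k$-block is a cell with overlap $R_{1,2}/\sqrt{V_k}$. A $(k+1)$-block is then the model \eqref{e:cell-model} with $t=T_k:=\beta^2L^{(1-\alpha)k}V_k$, and
\[
T_{k+1}=T_k\,\E\la S_{1,2}^2\ra/\rho^2 .
\]
Scale invariance therefore requires $S_{1,2}$ to be of order $\rho$. The overlap of a critical SK model with $L$ spins has order $L^{-1/3}$, and $\rho\gg L^{-1/3}$ exactly when $\alpha>1/3$. In this range, every block must sit on the low temperature side of its own critical window.

There, Theorem~\ref{t:step} gives $|S_{1,2}|\approx q$. Seen from outside, the block again resembles a single Ising spin, and the error does not accumulate from one scale to the next. The recursion becomes $T_{k+1}\approx((T_k-1)/2\rho)^2$, which has a repelling fixed point near $1+2\rho$. A connectedness argument shows that at $\beta_c$, the sequence $T_k-1$ stays of order $\rho$ forever.

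\subsection{Proof ideas: a localized cavity identity}

Two features make Theorem~\ref{t:step} delicate. The length of the vectors in a cell diverges with $k$, so the usual Gaussian concentration bounds are not uniform. Also, the value of $t$ is dictated by the previous scale, so we cannot average over it.

We observe a Gibbs sample through a very noisy Gaussian channel, and let $Q$ be the mean overlap of two samples from the posterior. Removing one cell and expanding to second order gives, up to small errors,
\begin{equation}\label{e:idea}
\E\la S_{1,2}^2\ra\approx2qQ-\E[S_{1,3}S_{2,3}]\le2qQ-Q^2\le q^2,
\end{equation}
where the three replicas in the middle expression come from the posterior. The same bound holds after tilting the disorder by a small negative power of $Z$. Integrating it in $t$ gives a sharp lower tail estimate for $Z$. Comparing this with an interpolation bound for two coupled replicas shows that $|S_{1,2}|$ essentially never exceeds $q$. A second interpolation shows that $Q\ge q-o(\rho)$. Both inequalities in \eqref{e:idea} are then nearly equalities.

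\subsection{On the scope of the results}

We need $L$ to be large, and we do not treat $\alpha\le1/3$. We show that the renormalization flow stays in a small neighborhood of an Ising spin, but not that it converges. Thus we do not prove that $P_n$ has a limit in law, and we do not expect the exponent in Theorem~\ref{t:exponents}(b) to be sharp. Finally, $\beta_c$ is defined through the susceptibility, and we make no claim about $\beta>\beta_c$.

\subsection{Organization}

\begin{itemize}
\item In \S\ref{s:tools} we collect Gaussian interpolation formulas and estimates for a single cell.
\item In \S\ref{s:free-energy} we prove the cavity identity and deduce Theorem~\ref{t:step}(a).
\item In \S\ref{s:overlap} we prove parts (b) and (c) of Theorem~\ref{t:step}.
\item In \S\ref{s:critical} we iterate Theorem~\ref{t:step} and prove Theorems~\ref{t:main} and \ref{t:exponents}.
\end{itemize}
From now on $\alpha\in(1/3,1)$ is fixed and $L$ is large. Unless stated otherwise, constants $c,C>0$ depend only on $\alpha$. The notation $o(\cdot)$ refers to $L\to\infty$, uniformly in the cell, in $t$, and in the scales $k,n$.

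\section{Gaussian interpolation estimates}\label{s:tools}

This section provides estimates that involve only overlaps between distinct replicas, and never the length of a spin.
\begin{itemize}
\item In \S\ref{ss:derivative} we record the derivative formula used throughout.
\item In \S\ref{ss:comparison} we derive three comparison inequalities.
\item In \S\ref{ss:cell} we apply these to an admissible cell.
\end{itemize}

\subsection{The derivative formula}\label{ss:derivative}

Let $Y_u$, $u\in[0,1]$, be centered Gaussian processes on a finite set, with covariance $K_u$ smooth in $u$. Write $\dot K=\partial_uK_u$ and $z_y=e^{\overline{Y_u(y)}}$. Gaussian integration by parts gives
\begin{equation}\label{e:ibp}
\frac{d}{du}\E F(z)=\frac12\sum_{y,y'}\dot K(y,y')\,\E\big[z_yz_{y'}\,\partial_{z_y}\partial_{z_{y'}}F(z)\big]
\end{equation}
for all the functions $F$ considered below.

Let $\lambda_1,\lambda_2$ be random probability measures on the same set, independent of $Y_u$, and put $Z_j=\int z\,d\lambda_j$. A \emph{replica of type $j$} is a sample from $z\lambda_j/Z_j$. For real exponents $a_1,a_2$ and a function $f$ of $m_j$ replicas of type $j$, let $\cN_u(f)=\E[Z_1^{a_1}Z_2^{a_2}\la f\ra]$. Then \eqref{e:ibp} yields
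\begin{equation}\label{e:derivative}
\frac d{du}\cN_u(f)=\cN_u(\partial_uf)+\sum_ec_e\,\cN_u(f\dot K_e).
\end{equation}
The sum is over the following pairs $e$ of distinct replicas, where $b_j=a_j-m_j$:
\begin{itemize}
\item two replicas of $f$, with $c_e=1$;
\item a replica of $f$ and a new replica of type $j$, with $c_e=b_j$;
\item two new replicas of type $j$, with $c_e=\binom{b_j}2$;
\item one new replica of each type, with $c_e=b_1b_2$.
\end{itemize}

We also need a version in which replicas are sampled in \emph{couples} $(1,2),(3,4),\ldots$. Let $\lambda$ be a random exchangeable measure on pairs, of mass at most one, and let $D$ be a symmetric function. For $p\in(0,1]$, put
\[
\Xi=\int z_yz_{y'}e^{uD(y,y')}\,d\lambda(y,y'),\qquad\cN_u(f)=\E[\Xi^p\la f\ra].
\]
A formula of the form \eqref{e:derivative} holds again, with coefficients polynomial in $p$ and with $\dot K_e+D_e$ in place of $\dot K_e$ when $e$ is a couple. In particular,
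\begin{equation}\label{e:couples}
\frac d{du}\cN_u(1)=p\,\cN_u\Big(\dot K_{1,2}+D_{1,2}-\frac{1-p}2\big(\dot K_{1,3}+\dot K_{1,4}+\dot K_{2,3}+\dot K_{2,4}\big)\Big).
\end{equation}
In either setting, pairs of replicas fall into at most three \emph{classes}, according to their types or to whether they form a couple. The law of a pair depends only on its class.

\subsection{Comparison inequalities}\label{ss:comparison}

Part (a) of the next lemma is Lata\l a's argument.

\begin{lem}\label{l:compare}
Suppose that there is one type of replica and $K_u=uK$. Let $\la\cdot\ra_u$ be the Gibbs average at time $u$, and $Z$ the partition function at $u=1$.
\begin{enumerate}
\item Let $X\ge|K|$ be a symmetric function of two replicas, and let $\varphi\ge0$ be nondecreasing. Then
\[
\E\la\varphi(X)\ra_u\le\E\la\varphi(X)e^{8X}\ra_0,\qquad-\E\log Z\le\tfrac12\log\E\la e^{9X}\ra_0 .
\]
\item Let $p\ge0$ and $\phi(p)=\log\E Z^{-p}$. For any function $f$ of two replicas,
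\[
e^{-\phi(p)}\,\E[Z^{-p}\la f\ra_1]\le\log\E\la e^{f+K}\ra_0+(2+p)\phi'(p).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (a), let $f_u=\varphi(X_{1,2})e^{8(1-u)X_{1,2}}$. By \eqref{e:derivative},
\[
\frac d{du}\E\la f_u\ra_u\le\E\la f_u\,(2X_{1,3}+2X_{2,3}+3X_{3,4}-7X_{1,2})\ra_u .
\]
This is nonpositive by the rearrangement inequality, since all $X_{a,b}$ have the same law and $f_u$ is nondecreasing in $X_{1,2}$. The first bound follows. For the second, use $-\E\log Z=\frac12\int_0^1\E\la K\ra_u\,du$, Jensen's inequality, and the first bound with $\varphi=\exp$.

For (b), we have $\E\la e^{f+K}\ra_0=\E[Z^2\la e^f\ra_1]$. Jensen's inequality under the law tilted by $Z^{-p}$ gives
\[
\log\E[Z^2\la e^f\ra_1]\ge\phi(p)-(2+p)\phi'(p)+e^{-\phi(p)}\E[Z^{-p}\la f\ra_1].
\]
Finally, $\phi(p)\ge0$ because $\E Z=1$.
\end{proof}

\begin{lem}\label{l:absorb}
There is an absolute constant $C_0$ with the following property. Consider either setting of \S\ref{ss:derivative}, with exponents bounded by $2$ in absolute value. Suppose that the factor attached to each pair $e$ in \eqref{e:derivative} has the form $\Lambda_er_e$, where $r_e$ does not depend on $u$, and that $\cN_u(e^{C_0\Lambda_e^2})\le C_1\cN_u(1)$ for all $u$ and $e$. Then, summing over one pair from each class,
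\[
\sum_e\cN_u(e^{r_e^2/4})\le C\sum_e\cN_0(e^{r_e^2/2}),
\]
where $C$ depends only on $C_1$.
\end{lem}

\begin{proof}
Put $\gamma=\frac12-\frac u4$ and $M(u)=\sum_e\cN_u(e^{\gamma r_e^2})$. By \eqref{e:derivative}, $M'(u)$ is the sum of $-\frac14\sum_e\cN_u(r_e^2e^{\gamma r_e^2})$ and boundedly many terms $O(1)\,\cN_u(e^{\gamma r_e^2}|\Lambda_{e'}r_{e'}|)$. For $\eta\in(0,1)$, use $|\Lambda r|\le\eta(r^2+\Lambda^2/\eta^2)$ and the inequality $be^{\gamma a}\le ae^{\gamma a}+be^{\gamma b}$ for $a,b\ge0$. This gives
\[
e^{\gamma r_e^2}|\Lambda_{e'}r_{e'}|\le\eta\Big(2r_e^2e^{\gamma r_e^2}+r_{e'}^2e^{\gamma r_{e'}^2}+e^{2\Lambda_{e'}^2/\eta^2}\Big).
\]
If $\eta$ is a small absolute constant, the first two terms are absorbed by the negative term in $M'(u)$. With $C_0=2/\eta^2$, we get $M'(u)\le C\cN_u(1)\le CM(u)$. Gr\"onwall's inequality finishes the proof.
\end{proof}

\subsection{Estimates for a single cell}\label{ss:cell}

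\begin{lem}\label{l:annealed}
For an admissible cell and $0\le b\le c$,
\[
\log\E\la e^{(1+b)LS_{1,2}^2/2}\ra_0\le A(b):=C(\log L+b^2L).
\]
This remains true if $x_1$ is replaced by $\sqrt u\,x_1$ for some $u\in[0,1]$.
\end{lem}

\begin{proof}
The law of $r_{1,2}$ is symmetric, and $j!\le(2/3)^{j-1}(2j-1)!!$. Hence, for $u\in[0,1]$,
\[
\E\la e^{\lambda ur_{1,2}}\ra\le\tfrac32e^{\lambda^2/3}-\tfrac12\le\exp\big(\lambda^2/2-c\min(\lambda^2,\lambda^4)\big).
\]
Linearizing the square by a Gaussian integral, we bound the expectation in the lemma by
\[
\sqrt L\int_{\mathbb R}\exp\Big(L\big(b\lambda^2/2-c\min(\lambda^2,\lambda^4)\big)\Big)\,d\lambda\le C\sqrt L\,e^{Cb^2L}.\qedhere
\]
\end{proof}

In the next lemma, $\la\cdot\ra$ is the average over one admissible cell. The processes $G_v(x)=\sqrt v\,(g,x)$ and $G'_q(x)=\sqrt q\,(g',x)$ are built from independent standard Gaussian vectors $g,g'$.

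\begin{lem}\label{l:expansion}
\begin{enumerate}
\item For $p\in(0,1]$ and $0\le v\le s\le1$,
\[
\frac1p\log\E\Big\la e^{\overline{G_v(x^1)}+\overline{G_v(x^2)}+(s-v)r_{1,2}}\Big\ra^p\le\frac{s^2}2-(1-p)v^2-2wsv^2+\frac83wv^3+C(ps^3+s^4).
\]
\item For $0\le v\le1$, we have $\E\log\la e^{\overline{G_v}}\ra\le-v^2/4+wv^3/3+Cv^4$.
\item For $a\in(0,1)$, $0\le q\le1$ and $0\le v\le q^2$,
\[
\E\Big[\la e^{\overline{G'_q}+\overline{G_v}}\ra^a\,\la e^{\overline{G'_q}}\ra^{-a}\Big]\le1-\tfrac12a(1-a)qv+Cq^4 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
In (a) and (c), multiply the parameters $s,v,q$ by $u\in[0,1]$. The expectation becomes $\cN_u(1)$, for couples in (a), and for two types with exponents $(a,-a)$ in (c). (To give the two types different fields, place them on disjoint copies of the configuration space.) The factors in \eqref{e:derivative} are $\Lambda_er_e$ with deterministic $\Lambda_e$. In (a), $\Lambda_e=s$ within a couple and $\Lambda_e=v$ otherwise. In (c), $\Lambda_e=q+v$ for two replicas of the first type and $\Lambda_e=q$ otherwise.

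Admissibility gives $\E\la e^{r_{1,2}^2/2}\ra\le2$, so Lemma~\ref{l:absorb} bounds the moments of each $r_e$ under $\cN_u$. The fourth derivative of $\cN_u(1)$ is therefore $O(q^4)$ in (c). It is $O(ps^4)$ in (a), because of the prefactor in \eqref{e:couples}.

The derivatives at $u=0$ are polynomials in the exponents, so they can be computed at positive integer exponents. There $\cN_u(1)=\E\la\exp(u\sum_e\Lambda_er_e)\ra$, with the sum over all pairs of replicas. By sign symmetry, a product of overlaps has mean zero unless every replica occurs an even number of times. Among products of one, two or three overlaps, only squares and triangles survive. The cubic Taylor polynomial at $u=1$ is thus
\[
1+\tfrac14\Tr\Lambda^2+\tfrac w6\Tr\Lambda^3,
\]
where $\Lambda$ is the symmetric matrix with entries $\Lambda_e$ and zero diagonal. In (a), counting pairs and triangles among $p$ couples gives
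\[
\tfrac14\Tr\Lambda^2=p\Big(\frac{s^2}2-(1-p)v^2\Big),\qquad\tfrac16\Tr\Lambda^3=p(1-p)\Big(-2sv^2+\frac43(2-p)v^3\Big),
\]
and (a) follows from $\log y\le y-1$. In (c) the total number of replicas is zero, so both traces vanish at $v=0$. We find $\Tr\Lambda^2=a(a-1)(2qv+v^2)$ and $\Tr\Lambda^3=O(q^2v)$, which gives (c). For (b), take $s=v$ in (a), apply Jensen's inequality and let $p\downarrow0$.
\end{proof}

\section{The cavity identity and the free energy}\label{s:free-energy}

In this section we prove Theorem~\ref{t:step}(a). We work with the model \eqref{e:cell-model} for an admissible cell, and set
\[
\tau=t-1,\qquad\ell=\log L,\qquad\theta=\ell^{-10},\qquad p_0=\theta^4 .
\]
By Jensen's inequality, it is enough to prove the following bound on a negative moment.

\begin{ppn}\label{p:negative}
For $t\in[0,1+3\rho]$ and $p=2p_0$, we have $\log\E Z^{-p}\le pL\big(wq^3/6+o(\rho^3)\big)$.
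\end{ppn}

We first introduce the localized system. For $v\ge0$ and an independent standard Gaussian vector $g$, let
\[
Z_*=\big\la\exp\big(\overline H(\sigma)+\sqrt v\,(g,\sigma)-v\|\sigma\|^2/2\big)\big\ra_0,\qquad\zeta=Z_*/Z .
\]
Samples from the corresponding Gibbs measure are called \emph{starred} and are labeled $1,2,3,\ldots$. When both kinds of replica are present, samples from the measure \eqref{e:cell-model} are labeled $0,0'$. For $u\in[0,1]$, we also consider the system in which $x_1$ is replaced by $\sqrt u\,x_1$ in $H$, in the field and in $S$. For $p\ge0$, define in this system
\[
\cN_u(f)=\E\big[Z_*Z^{-1-p}\la f\ra\big],\qquad\nu(f)=\cN_1(f)/\cN_1(1).
\]
Since $\E_g\zeta=1$, we have $\cN_u(1)=\E Z^{-p}\ge1$. Conditionally on the cells and on $H$, the weight $\zeta$ gives $g$ the law of $\sqrt v\,\sigma+g'$, where $\sigma$ is a Gibbs sample and $g'$ is standard Gaussian. The starred measure is the posterior law of $\sigma$. In particular, a pair containing at most one starred replica has the law of an unstarred pair.

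The proof of Proposition~\ref{p:negative} uses a rough a priori estimate and the cavity identity.

\begin{lem}\label{l:apriori}
The following hold uniformly in $u\in[0,1]$.
\begin{enumerate}
\item Let $0\le p\le\theta^3/27$. Then $\log\E Z^{-p}$ is at most $Cp\theta^{-3}\ell$ for $t\le1-\theta$, and at most $Cp\theta^2L$ for $t\le1+\theta$.
\item Let $t\le1+\theta$, $p\le2p_0$ and $v\le\theta^2$. For every pair $e$ and $s\ge0$,
\[
\cN_u(\one\{|S_e|\ge s\})\le\E\Big[Z^{-p}\big\la e^{vL|S_{0,0'}|}\one\{|S_{0,0'}|\ge s\}\big\ra^{p_0/2}\Big]\le\exp\big(p_0L(C\theta^2-\theta s^2/8)\big).
\]
\end{enumerate}
\end{lem}

\begin{ppn}[Cavity identity]\label{p:cavity}
For $t\in[1-\theta,1+3\rho]$, $p\in[0,2p_0]$ and $v\in[0,\theta^2]$,
\[
wt^2\,\nu\big(S_{1,3}S_{2,3}+(1+p)S_{1,0}S_{2,0}\big)=\tau\,\nu(S_{1,2})+O\Big(\frac{\nu(S_{1,2}^2)+\nu(S_{0,0'}^2)}\ell+v+\frac{\ell^4}L\Big).
\]
\end{ppn}

To interpret its terms, let $m$ and $\Gamma_*$ be the mean and covariance of $\sigma/\sqrt L$ under the starred measure. Put
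\[
Q=Q(v)=\nu(S_{1,2})=\nu(\|m\|^2),\qquad U=\nu(S_{0,0'}^2)=\nu(\Tr\Gamma^2).
\]
Note that $U$ does not depend on $v$.

\begin{lem}\label{l:localization}
The function $Q$ is nondecreasing, and for $v>0$,
\begin{gather*}
\nu(S_{1,3}S_{2,3})\ge\nu(\|m\|^4)\ge Q^2,\qquad\nu(S_{1,2}^2)\le2\nu(\|m\|^4)+2Q'(v)/L,\\
\nu(S_{1,0}S_{2,0})=\nu\big((m,\Gamma m)\big)\ge U-Q/(vL).
\end{gather*}
\end{lem}

\begin{proof}
Applying \eqref{e:derivative} in the variable $v$ gives
\[
Q'(v)=L\,\nu\big(S_{1,2}(S_{1,2}-S_{1,3}-S_{2,3}+S_{3,4})\big)=L\,\nu(\|\Gamma_*\|_F^2).
\]
Also $\la S_{1,3}S_{2,3}\ra=\|m\|^4+(m,\Gamma_*m)$ and $\la S_{1,2}^2\ra=\|mm^\top+\Gamma_*\|_F^2$. This proves monotonicity and the first line.

Condition on the cells and on $H$, and put $\gamma=vL$. The error covariance of the posterior mean is at most that of the best linear estimator, so $\E_g[\zeta\Gamma_*]\preceq\Gamma(I+\gamma\Gamma)^{-1}$. Equivalently,
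\[
\E_g[\zeta\,mm^\top]\succeq\gamma\Gamma^2(I+\gamma\Gamma)^{-1}.
\]
Using this inequality twice,
\[
\E_g[\zeta\,(m,\Gamma m)]\ge\Tr\Gamma^2-\Tr\big(\Gamma^2(I+\gamma\Gamma)^{-1}\big)\ge\Tr\Gamma^2-\gamma^{-1}\E_g[\zeta\|m\|^2].
\]
Averaging with weight $Z^{-p}$ gives the second line.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:negative}]
Since $\theta^{-3}\ell=o(L\rho^3)$, Lemma~\ref{l:apriori}(a) covers $t\le1-\theta$. For larger $t$ we use
\begin{equation}\label{e:dt}
\partial_t\log\E Z^{-p}=\tfrac14p(1+p)L\,U,
\end{equation}
which is a case of \eqref{e:derivative}, and we bound $U$.

Let $\omega=\max(-\tau,\rho)$ and consider $v$ with $L^\kappa\le vL\omega\le L^{2\kappa}$. Such $v$ satisfy
\[
\ell^4/L\le v\le L^{-\kappa}\rho^3/\omega\le\theta^2 .
\]
By Lemma~\ref{l:apriori}(b), $0\le Q\le1$. Over this range, $\log v$ increases by $\kappa\ell$ and $\log(Q+1/L)$ increases by at most $2\ell$. We can therefore choose $v$ with $vQ'(v)\le C(Q+1/L)$. For this $v$,
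\[
Q'(v)/L+Q/(vL)\le CL^{-\kappa}\omega Q+Cv .
\]
Insert Lemma~\ref{l:localization} into Proposition~\ref{p:cavity}, and absorb the error $O\big((\nu(\|m\|^4)+U)/\ell\big)$ into the left side. The result is
\[
(1-o(1))\,w\,(Q^2+U)\le(\tau+CL^{-\kappa}\omega)\,Q+CL^{-\kappa}\rho^3/\omega .
\]
If $\tau\le-\rho$, the coefficient of $Q$ is negative, so $U\le CL^{-\kappa}\rho^3/|\tau|$. The integral of this over $\tau\in[-\theta,-\rho]$ is $o(\rho^3)$. If $\tau\ge-\rho$, then
\[
U\le(2q+o(\rho))Q-Q^2+o(\rho^2)\le q^2+o(\rho^2).
\]
Since $\int_0^{\tau}(y/2w)^2\,dy=2wq^3/3$ for $\tau\ge0$, integrating \eqref{e:dt} from $1-\theta$ to $t$ proves the claim.
\end{proof}

It remains to prove Lemma~\ref{l:apriori} and Proposition~\ref{p:cavity}.

\subsection{The a priori estimate}

\begin{proof}[Proof of Lemma~\ref{l:apriori}]
Let $\phi(t,p)=\log\E Z^{-p}$. It is convex in $p$, nonnegative, and zero at $p=0$, so $\partial_p\phi\ge0$. Fix a small $b\ge0$ and let $t<1+b$. Apply Lemma~\ref{l:compare}(b) with $f=(1+b-t)LS^2/2$, together with Lemma~\ref{l:annealed} and \eqref{e:dt}, which holds for every $u$. For $p\le1$ we get
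\[
\partial_t\phi\le\frac p{1+b-t}\big(A(b)+3\,\partial_p\phi\big).
\]
Along a curve $p(t)\le1$ proportional to $(1+b-t)^3$, this reads $\frac d{dt}\phi(t,p(t))\le-p'(t)A(b)/3$. Hence, for $t_1\le t_2$,
\[
\phi(t_2,p(t_2))\le\phi(t_1,p(t_1))+p(t_1)A(b)/3 .
\]
Taking $b=0$, $t_1=0$ and $t_2\le1-\theta$, we have $p(t_1)\le\theta^{-3}p(t_2)$, which gives the first bound in (a). Taking $b=2\theta$, $t_1=1-\theta$ and $t_2\le1+\theta$, we have $p(t_1)\le27p(t_2)$, which gives the second.

For (b), let $I_e=\one\{|S_e|\ge s\}$ and $X=\la e^{vL|S_{0,0'}|}I_{0,0'}\ra$. For a starred pair, Cauchy--Schwarz gives
\[
\E_g[\zeta\la I_{1,2}\ra]\le\E_g[\zeta^2\la I_{1,2}\ra]^{1/2}=\la e^{vLS_{0,0'}}I_{0,0'}\ra^{1/2}\le X^{1/2}.
\]
For any other pair, $\E_g[\zeta\la I_e\ra]=\la I_{0,0'}\ra\le X$. In both cases the left side is at most $1$, and so it is at most $X^{p_0/2}$. This is the first inequality. By Cauchy--Schwarz and Jensen's inequality,
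\begin{equation}\label{e:holder}
\E[Z^{-p}X^{p_0/2}]\le\big(\E Z^{-2p-2p_0}\big)^{1/2}\big(\E[Z^2X]\big)^{p_0/2}.
\end{equation}
Using $v|S|\le\theta S^2/4+v^2/\theta$ and Lemma~\ref{l:annealed} with $b=2\theta$,
\[
\E[Z^2X]=\E\big\la e^{tLS^2/2+vL|S|}\one\{|S|\ge s\}\big\ra_0\le\exp\big(C\theta^2L-\theta Ls^2/4\big).
\]
Together with (a), this proves the second inequality.
\end{proof}

\subsection{The cavity expansion}

\begin{proof}[Proof of Proposition~\ref{p:cavity}]
Let $r_e$ be the overlap of the pair $e$ in the first cell, before scaling by $\sqrt u$. We apply \eqref{e:derivative} with exponent $1$ for the starred type and $-1-p$ for the unstarred type. Here
\[
\partial_uS_e=r_e/L,\qquad\dot K_e=\Lambda_er_e,\qquad\Lambda_e=tS_e+v\,\one\{\text{both replicas of $e$ are starred}\}.
\]

We begin with the error terms. Lemma~\ref{l:apriori}(b) and $\cN_u(1)\ge1$ verify the hypothesis of Lemma~\ref{l:absorb}, so $\cN_u(e^{r_e^2/4})\le C\cN_0(1)$. By these two tail bounds and Cauchy--Schwarz, in the average of any monomial of bounded degree we may restrict to
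\[
|r_e|\le\ell,\qquad|S_e|\le C\sqrt\theta=C\ell^{-5}
\]
for all pairs involved, at a cost of $O(L^{-10})\,\cN_0(1)$. On this event $|\dot K_e|\le C\ell^{-4}$. Let $E(u)=\sum_e\cN_u(S_e^2)$, with one pair from each class. Then \eqref{e:derivative} gives
\[
\Big|\frac d{du}\cN_u(1)\Big|\le C\ell^{-4}\cN_0(1),\qquad|E'(u)|\le C\ell^{-4}E(u)+C\cN_0(1)/L .
\]
Consequently $\cN_0(1)\le2\cN_1(1)$ and $E(u)\le2E(1)+C\cN_1(1)/L$. Define
\[
\cE=E(1)/\ell+(v+\ell^4/L)\,\cN_1(1).
\]
Call a monomial \emph{negligible} if it has at most four factors $r_e$, and in addition has either three factors of the form $S_e$ or $\Lambda_e$, or a factor $1/L$. The bounds above show that its $\cN_u$-average is $O(\cE)$, uniformly in $u$.

At $u=0$ the first cell is independent of everything else, and replicas of both types sample it from $\mu_1$. As in Lemma~\ref{l:expansion}, a product of one, two or three factors $r_e$ then averages to zero unless it is a square or a triangle.

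Let $F(u)=\cN_u(r_{1,2})$. The cells are exchangeable at $u=1$, so $F(1)=\cN_1(S_{1,2})$. We have $F(0)=0$ and $F'(0)=\cN_0(\Lambda_{1,2})$. In $F''(0)$, the terms coming from $\partial_u\Lambda_e$ contain $r_{1,2}r_e^2$ and vanish. The only other contributions are triangles on $1$, $2$ and a new replica. The first differentiation joins the new replica to $1$ or $2$, with coefficient $1-2=-1$ if it is starred and $-1-p$ otherwise. The second closes the triangle with coefficient $1$. Thus
\[
F''(0)=-2w\,\cN_0\big(\Lambda_{1,3}\Lambda_{2,3}+(1+p)\Lambda_{1,0}\Lambda_{2,0}\big).
\]
Every term of $F'''(u)$ is negligible. Taylor's formula gives
\[
\cN_1(S_{1,2})=t\,\cN_0(S_{1,2})-wt^2\,\cN_0\big(S_{1,3}S_{2,3}+(1+p)S_{1,0}S_{2,0}\big)+O(\cE).
\]
Finally, we may replace $\cN_0$ by $\cN_1$ on the right side. For the quadratic terms, the first derivative in $u$ consists of negligible terms. For $\cN_u(S_{1,2})$, the first derivative vanishes at $u=0$, since each term has exactly one factor $r_e$, and the second derivative consists of negligible terms. Dividing by $\cN_1(1)$ completes the proof.
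\end{proof}

\section{Concentration of the overlap}\label{s:overlap}

\subsection{The upper tail}

Here we prove Theorem~\ref{t:step}(b). Since $p_0L\rho^3\gg L^\kappa$, it follows from the next proposition, in which all replicas are unstarred.

\begin{ppn}\label{p:tail}
For every $\eps>0$ there is $c_\eps>0$ such that, for large $L$, $t\in[0,1+3\rho]$ and $s\ge q+\eps\rho$,
\[
\E\big[\la\one\{|S_{1,2}|\ge s\}\ra^{p_0/2}\big]\le\exp(-c_\eps\,p_0L\rho s^2).
\]
\end{ppn}

\begin{proof}
Suppose first that $t\le1-\theta$. Use \eqref{e:holder} with $p=v=0$, the first bound in Lemma~\ref{l:apriori}(a), and Lemma~\ref{l:annealed} with $b=0$. The left side is at most $\exp(Cp_0\theta^{-3}\ell-p_0\theta Ls^2/4)$. This suffices because $\theta\ge\rho$ and $\theta L\rho^2\gg\theta^{-3}\ell$. Similarly, Lemma~\ref{l:apriori}(b) with $p=v=0$ settles the case $s\ge C_2\sqrt\theta$, for a large constant $C_2$.

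Now let $t\ge1-\theta$ and $q+\eps\rho\le s\le C_2\sqrt\theta$. Put $p=p_0$ and $v=(s+q)/2$. Let $Y_u$ have covariance $u\frac{tL}2S^2+(1-u)vLS$, and define
\[
\Xi_u=\big\la e^{\overline{Y_u(\sigma^1)}+\overline{Y_u(\sigma^2)}}\one\{s\le S_{1,2}\le s+1/L\}\big\ra_0 .
\]
We always have $\dot K=L(tS^2/2-vS)\ge-Lv^2/(2t)$. Within a couple, $\dot K\le L(ts^2/2-vs)+C$. Therefore \eqref{e:couples} gives
\[
\frac1p\log\E\,\Xi_1^p\le\frac1p\log\E\,\Xi_0^p+L\Big(\frac{ts^2}2-vs+\frac{(1-p)v^2}t\Big)+C .
\]
In $\Xi_0$, bound the indicator by $e^{(s-v)L(S_{1,2}-s)}$. The resulting expectation factorizes over the cells, and Lemma~\ref{l:expansion}(a) yields
\[
\frac1{pL}\log\E\,\Xi_1^p\le\frac{\tau s^2}2-\frac{(1-p)\tau v^2}t-2wsv^2+\frac83wv^3+o(s^3).
\]
If $\tau\ge0$, then $\tau=2wq$ and the first two terms equal $wq(s^2-2v^2)+o(s^3)$. If $\tau<0$, then $q=0$, $v=s/2$, and their sum is negative. In both cases, substituting for $v$ gives
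\[
\frac1{pL}\log\E\,\Xi_1^p\le w\Big(qs^2-\frac{(s+q)^3}6\Big)+o(s^3)=-\frac{wq^3}3-\frac w6(s-q)^3+o(s^3).
\]
The term $-wq^3/3$ cancels exactly against Proposition~\ref{p:negative}:
\begin{align*}
\E\big[\la\one\{s\le S_{1,2}\le s+1/L\}\ra^{p/2}\big]&\le(\E\,\Xi_1^p)^{1/2}(\E Z^{-2p})^{1/2}\\
&\le\exp\Big(-\frac{pL}2\Big(\frac w6(s-q)^3-o(s^3)\Big)\Big).
\end{align*}
Since $q\le2\rho$ and $s\ge q+\eps\rho$, this is at most $\exp(-c_\eps pL\rho s^2)$. Now cover $[s,C_2\sqrt\theta]$ by at most $L$ intervals of length $1/L$, and use the subadditivity of $y\mapsto y^{p/2}$ and the symmetry of $S_{1,2}$. The resulting factor $O(L)$ is harmless because $pL\rho^3\gg\ell$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{t:step}(c)]
Here $\rho/7\le q\le2\rho$. Fix a small $\eps>0$, and put
\[
\eta=\min(\eps,\ \eps c_\eps/2,\ 1/49),\qquad v=\eta\rho^2 .
\]
We use the localized system of \S\ref{s:free-energy} with this $v$ and with $p=0$.

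We first bound the starred overlap from above. Let $s\ge q+\eps\rho$ and $s_j=s+j/L$. By the first inequality in Lemma~\ref{l:apriori}(b), subadditivity, and Proposition~\ref{p:tail},
\[
\nu(|S_{1,2}|\ge s)\le\sum_{j\ge0}\exp\big(p_0vLs_j-c_\eps p_0L\rho s_j^2\big)\le\exp(-L^\kappa s^2/\rho^2),
\]
where we used $v\le c_\eps\rho s_j/2$. Hence
\begin{equation}\label{e:starred-upper}
\nu(S_{1,2}^2)\le(q+\eps\rho)^2+o(\rho^2).
\end{equation}

Next we show that
\begin{equation}\label{e:Q-lower}
Q(v)\ge q-o(\rho).
\end{equation}
Fix $a\in(1/2,1)$. Let $Z_{*,u}$ be defined like $Z_*$, with $H$ replaced by a process of covariance $u\frac{tL}2S^2+(1-u)qLS$, and set
\[
G(u)=a^{-1}\,\E\log\E_gZ_{*,u}^a .
\]
By \eqref{e:ibp}, $G'(u)$ equals $-\frac12$ times an average of $\dot K$ over pairs of starred replicas. In this average $g$ has law tilted by $Z_{*,u}^a$; the two replicas share $g$ with probability $1-a$, and use independent copies of it with probability $a$. Since $\dot K\ge-Lq^2/(2t)$, we get $G'(u)\le Lq^2/(4t)$. At $u=0$ the cells decouple. By Lemma~\ref{l:expansion}(b),(c) and $\log y\le y-1$,
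\[
G(0)\le L\Big(-\frac{q^2}4+\frac{wq^3}3-\frac{1-a}2qv+Cq^4\Big).
\]
As $t=1+2wq$, it follows that
\[
G(1)\le L\Big(-\frac{wq^3}6-\frac{1-a}2qv+C\rho^4\Big).
\]
Combining this with Theorem~\ref{t:step}(a) and Jensen's inequality,
\[
-(1-a)\,\E[\zeta\log\zeta]\le\E\log\E_g\zeta^a=a\big(G(1)-\E\log Z\big)\le-\frac{a(1-a)}2Lqv+o(L\rho^3).
\]
On the other hand, \eqref{e:derivative} gives $\partial_v\E\zeta^b=\binom b2L\,\E[\zeta^b\la S_{1,2}\ra]$ for real $b$. Differentiating at $b=1$ and using the monotonicity of $Q$,
\[
\E[\zeta\log\zeta]=\frac L2\int_0^vQ(y)\,dy\le\frac{Lv}2\,Q(v).
\]
Thus $Q(v)\ge aq-o(\rho)$ for each fixed $a$, which proves \eqref{e:Q-lower}.

Now apply Proposition~\ref{p:cavity}. Its error term is $O(\eps\rho^2)$, by \eqref{e:starred-upper} and Theorem~\ref{t:step}(b). Also $\nu(S_{1,3}S_{2,3})\le\nu(S_{1,2}^2)$ by Cauchy--Schwarz. So \eqref{e:starred-upper} and \eqref{e:Q-lower} give
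\[
\nu\big((m,\Gamma m)\big)\ge2qQ-\nu(S_{1,2}^2)-C\eps\rho^2\ge q^2-C\eps\rho^2 .
\]
Finally,
\[
\nu\big((m,\Gamma m)\big)^2\le\E\|\Gamma\|_\op^2\cdot\nu(\|m\|^4)\le\E\|\Gamma\|_\op^2\cdot\nu(S_{1,2}^2).
\]
With \eqref{e:starred-upper}, this gives $\E\|\Gamma\|_\op^2\ge q^2-C\eps\rho^2$ for large $L$. Since $\eps$ was arbitrary, the proof is complete.
\end{proof}

\section{Identification of the critical behavior}\label{s:critical}

\subsection{The renormalization flow}\label{ss:flow}

We return to the hierarchical model. Put
\[
V_k=\E\la R_{1,2}^2\ra_{k,\beta},\qquad T_k=\beta^2L^{(1-\alpha)k}V_k,\qquad J=[1+\rho/3,\,1+3\rho].
\]
Each $T_k$ is continuous in $\beta$, and $T_0=\beta^2$. Let \emph{cell $k$} be the image of the Gibbs measure on $\Lambda_k$ under $\sigma\mapsto L^{-k/2}V_k^{-1/4}\sigma$. Its overlap is $r_{1,2}=R_{1,2}/\sqrt{V_k}$, and we write $w_k$ for its triangle moment. Cell $0$ is admissible.

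By \eqref{e:cov}, the Gibbs measure on $\Lambda_{k+1}$ is the model \eqref{e:cell-model} built from cell $k$, with $t=T_k$ and $S_{1,2}=R_{\Lambda_{k+1}}/\sqrt{V_k}$. (All configurations have the same length, so $\overline H-H$ is constant.) Consequently
\begin{equation}\label{e:recursion}
T_{k+1}=T_k\,\E\la S_{1,2}^2\ra/\rho^2 .
\end{equation}
This subsection proves the following proposition.

\begin{ppn}\label{p:flow}
We have $\beta_c<\infty$. At $\beta=\beta_c$, for every $k\ge0$, cell $k$ is admissible and $T_k\in J$. Moreover, for each fixed $A>0$, its overlap satisfies
\begin{equation}\label{e:near-ising}
\E\la e^{A|r_{1,2}^2-1|}\ra=1+o(1).
\end{equation}
\end{ppn}

We need two lemmas, one for a step inside $J$ and one for a step below it.

\begin{lem}\label{l:inside}
Suppose that cell $k$ is admissible and $T_k\in J$, and let $q=(T_k-1)/(2w_k)$. Then $T_{k+1}=(1+o(1))q^2/\rho^2$, and cell $k+1$ is admissible and satisfies \eqref{e:near-ising}.
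\end{lem}

\begin{proof}
We have $\rho/7\le q\le2\rho$. By Theorem~\ref{t:step}(b), $\E\la|S_{1,2}|^j\ra\le(1+o(1))q^j$ for $j=2,3$. By Theorem~\ref{t:step}(c) and Jensen's inequality, $\E\Tr\Gamma^j\ge(1-o(1))q^j$ for $j=2,3$. Now
\[
\la S_{1,2}^2\ra=\Tr\Gamma^2,\qquad\la S_{1,2}S_{2,3}S_{3,1}\ra=\Tr\Gamma^3\le\la|S_{1,2}|^3\ra .
\]
Thus $\E\la S_{1,2}^2\ra=(1+o(1))q^2$ and $w_{k+1}=1+o(1)$. The formula for $T_{k+1}$ follows from \eqref{e:recursion}.

The overlap of cell $k+1$ is $r=S_{1,2}/(\E\la S_{1,2}^2\ra)^{1/2}$. By Theorem~\ref{t:step}(b),
\[
\E\la e^{Ar^2}\one\{|r|>1+\eps\}\ra=o(1)
\]
for all fixed $A,\eps>0$. Since $\E\la r^2\ra=1$, this forces $r^2\to1$ in probability, and \eqref{e:near-ising} follows. Finally, $r^{2j}\le j!\,e^{r^2}$ gives $\E\la r^{2j}\ra\le1.1^{2j}+j!/10\le j!$ for all $j\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:SK}]
Apply Lemma~\ref{l:inside} with $k=0$, $L=N$ and $\alpha=1-2a$. Then $\rho=N^{-a}$, $T_0=(1+\rho)^2\in J$ and $q=(1+o(1))\rho$.
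\end{proof}

\begin{lem}\label{l:below}
If cell $k$ is admissible and $T_k<\min J$, then $\chi(\beta)<\infty$.
\end{lem}

\begin{proof}
We may assume $\beta>0$. Let $y_j=\beta L^{(1-\alpha)j/2}R_{1,2}$ under $\E\la\cdot\ra_{j,\beta}$, so that $T_j$ is its second moment. Say that a symmetric random variable is \emph{$a$-dominated} if its even moments are at most those of a centered Gaussian of variance $a$.

At step $k$ we have $q\le\rho/5.4$ and $y_{k+1}=\sqrt{T_k}\,S_{1,2}/\rho$. Theorem~\ref{t:step}(b) gives $\E\la e^{100y_{k+1}^2}\one\{|y_{k+1}|>1/5\}\ra\le1$. Hence
\[
\E\la y_{k+1}^{2i}\ra\le25^{-i}+i!\,100^{-i}\le i!\,20^{-i},\qquad i\ge1,
\]
and $y_{k+1}$ is $\frac1{20}$-dominated.

Suppose $y_j$ is $a_j$-dominated, with $a_j\le\frac1{20}$. On $\Lambda_{j+1}$, let $y$ be $L^{-1/2}$ times the sum of the variables $y_j$ of the $L$ sub-blocks. The top interaction has covariance $y^2/2$, and $y_{j+1}=L^{-\alpha/2}y$. Before this interaction is added, the summands are independent and symmetric, so $y$ is $a_j$-dominated. Lemma~\ref{l:compare}(a) with $X=y^2/2$ gives
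\[
\E\la y^{2i}\ra_{j+1,\beta}\le\E\la y^{2i}e^{4y^2}\ra_0\le(2i-1)!!\,a_j^i\,(1-8a_j)^{-i-1/2}.
\]
So we may take $a_{j+1}=L^{-\alpha}a_j(1-8a_j)^{-3/2}\le a_j/2$. The product of the factors $(1-8a_j)^{-3/2}$ converges, so $L^{\alpha j}a_j$ is bounded in $j$. Since $L^jV_j=\beta^{-2}L^{\alpha j}T_j$ and $T_j\le a_j$, we conclude that $\chi(\beta)<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flow}]
Call $\beta$ \emph{low} if the sequence $T_0,T_1,\ldots$ leaves $J$ and its first value outside $J$ lies below $J$. Call it \emph{high} if that value lies above $J$. By Lemma~\ref{l:inside}, all cells up to and including the exit time are admissible. By Lemma~\ref{l:below}, $\chi(\beta)<\infty$ for every low $\beta$.

We claim that both sets are open in $[0,\infty)$. For an admissible cell $j$, Lemma~\ref{l:inside} shows that $T_j=\max J$ implies $T_{j+1}>1.8$, and that $T_j=\min J$ implies $T_{j+1}<0.04$. So if $\beta$ is low with exit time $k$, then $T_j<\max J$ for all $j<k$, and $T_k<\min J$. These strict inequalities persist under small changes of $\beta$, and they imply that $\beta$ is low. The argument for high $\beta$ is symmetric.

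Zero is low, and large $\beta$ are high. Let $\beta_*$ be the smallest $\beta$ that is not low. It is a limit of low values, so it is not high. Hence $T_k\in J$ for all $k$ at $\beta_*$. In particular $L^kV_k=\beta_*^{-2}L^{\alpha k}T_k\to\infty$, and so $\beta_*=\beta_c$. The remaining assertions follow from Lemma~\ref{l:inside}; for cell $0$, \eqref{e:near-ising} is trivial.
\end{proof}

\subsection{Correlations and the overlap law}

From now on $\beta=\beta_c$. Proposition~\ref{p:flow} gives
\begin{equation}\label{e:Vk}
\beta_c^2\in J,\qquad V_k=(1+O(\rho))\,L^{(\alpha-1)k}.
\end{equation}
To study a $k$-block inside a larger system, fix $k\le n$ and let $M=L^{n-k}$. Let $\la\cdot\ra_0$ refer to the product of the Gibbs measures of the $M$ separate $k$-blocks. Put $r_B=R_B/\sqrt{V_k}$ for $B\in\cB_k$, and $X=\sum_{B\in\cB_k}r_B^2$. Let $Y$ be the part of $\beta_cH_n$ coming from levels $k+1,\ldots,n$, and let $Z^{>k}=\la e^{\overline Y}\ra_0$. By \eqref{e:cov} and convexity of the square, the covariance $K$ of $Y$ satisfies
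\begin{equation}\label{e:high-cov}
0\le K\le\frac{T_k}{2(1-L^{-\alpha})}X\le X .
\end{equation}
Adding the levels one at a time, and applying Theorem~\ref{t:step}(a) to each block of each level, we get
\begin{equation}\label{e:high-fe}
0\le-\E\log Z^{>k}\le\sum_{j=k+1}^nL^{n-j}\cdot CL\rho^3\le CM\rho^3 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The bounds on $\beta_c$ follow from \eqref{e:Vk}. The measure $P_n$ is symmetric, so the squared distance in (b) equals $\la(N^{(1-\alpha)/2}|R_{1,2}|-1)^2\ra_{n,\beta_c}$. Its expectation is $o(1)$ by \eqref{e:near-ising} and \eqref{e:Vk}. This proves (b).

For (a), fix $A>0$ and apply Lemma~\ref{l:compare}(b) with $p=0$ and $f=A\sum_B|r_B^2-1|$. All $k$-blocks play the same role. So \eqref{e:high-cov}, \eqref{e:high-fe} and \eqref{e:near-ising} give, after division by $M$,
\[
A\,\E\la|r_B^2-1|\ra_{n,\beta_c}\le\log\E\la e^{A|r_B^2-1|+r_B^2}\ra_0+C\rho^3\le1+o(1).
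\]
Since $A$ is arbitrary, the quantity $W_k=\E\la R_B^2\ra_{n,\beta_c}$, $B\in\cB_k$, equals $(1+o(1))L^{(\alpha-1)k}$, uniformly in $k\le n$.

By symmetry, $\E\la\sigma_i\sigma_j\ra_{n,\beta_c}^2$ has the same value $G_k$ for all pairs at distance $L^k$. Also $W_k$ is the average of $\E\la\sigma_i\sigma_j\ra^2_{n,\beta_c}$ over all $i,j$ in a $k$-block. Hence
\[
W_k=L^{-1}W_{k-1}+(1-L^{-1})G_k .
\]
As $L^{-1}W_{k-1}=O(L^{-\alpha})W_k$, we obtain $G_k=(1+o(1))L^{(\alpha-1)k}$, which is (a).
\end{proof}

\subsection{Deduction of the thermodynamic exponents}

\begin{proof}[Proof of Theorem~\ref{t:exponents}(a)]
In the notation above, the field has covariance $v_k\sum_{B\in\cB_k}r_B$, where
\[
v_k=hL^k\sqrt{V_k}=(1+O(\rho))\,hL^{(1+\alpha)k/2}.
\]
Let $Z^{>k}_h$ be defined like $Z^{>k}$, with the field added to $Y$. For every $k\le n$,
\begin{equation}\label{e:response}
\tfrac12Nh\,\bar q_n(h)=\E\log Z^{>k}-\E\log Z_h^{>k}.
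\end{equation}

For the upper bound, take the largest $k$ with $v_k\le1$; it exists because $v_0=h\le1$. The total covariance is bounded in absolute value by $2X+M$. By Lemma~\ref{l:compare}(a) and \eqref{e:near-ising}, $-\E\log Z_h^{>k}\le CM$. Thus \eqref{e:response} gives $h\bar q_n(h)\le CL^{-k}$.

For the lower bound, use Lemma~\ref{l:expansion}(b) to choose a constant $v_*\in(0,1]$ such that $\E\log\la e^{\overline{G_{v_*}}}\ra\le-v_*^2/8$ for all admissible cells. Take the smallest $k$ with $v_k\ge v_*$. Split the field into independent parts with parameters $v_*$ and $v_k-v_*$, and apply Jensen's inequality to the second part and to $Y$. This gives $\E\log Z_h^{>k}\le-Mv_*^2/8$. By \eqref{e:high-fe} and \eqref{e:response}, $h\bar q_n(h)\ge cL^{-k}$ for large $L$.

For both choices of $k$ we have $L^{-1}\le v_k\le L$. So $L^{-k}$ is comparable to $h^{2/(1+\alpha)}$, with constants depending on $L$. It remains to note that $2/(1+\alpha)-1=1/\delta$.
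\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exponents}(b)]
The law of $H_n$ is invariant under flipping any fixed set of spins. Hence the law of $H_n(\sigma^1)$ under $\E\la\cdot\ra_{n,\beta}$ is that of $H_n(1,\ldots,1)$ when the Gaussian law of the couplings is given the density
\[
2^Ne^{\beta H_n(1,\ldots,1)}\Big/\sum_\sigma e^{\beta H_n(\sigma)} .
\]
This density is log-concave in the couplings. By the Brascamp--Lieb inequality \cite{BL}, a log-concave reweighting of a Gaussian measure does not increase the variance of a linear function. Therefore
\[
\E\big\la(H_n-\la H_n\ra_{n,\beta})^2\big\ra_{n,\beta}\le\E H_n(1,\ldots,1)^2\le N
\]
for all $\beta$. By Cauchy--Schwarz, $|\partial_\beta\E\la f\ra_{n,\beta}|\le2\sqrt N$ for every function $f$ of two replicas with $|f|\le1$.

Take $f=\one\{R_{1,2}^2\ge N^{\alpha-1}/4\}$. By \eqref{e:near-ising} and \eqref{e:Vk}, $\E\la f\ra_{n,\beta_c}\ge3/4$. So if $\beta_c-\beta\le1/(8\sqrt N)$, then $\E\la f\ra_{n,\beta}\ge1/2$, and $\chi(\beta)\ge N^\alpha/8$. Choosing the largest such $n$ proves the claim. If there is no such $n$, then $\beta_c-\beta>1/8$ and the claim follows from $\chi(\beta)\ge1$.
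\end{proof}

\end{document}
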